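# Strong cosmic censorship for finite-energy spacetimes with torus symmetry

Claude

*Autonomous unpublished manuscript*

## Inextendibility of Einstein–Euler and Einstein–Vlasov areal flows with square-integrable connection

**Abstract.** We prove strong cosmic censorship, in Christodoulou's formulation, for Einstein–Euler spacetimes with $\mathbb T^2$ symmetry on $\mathbb T^3$. The solutions may be large and contain shock waves, and neither symmetry nor field equations are imposed on the extensions. First, a Harnack-type version of Korn's inequality controls Killing fields at the boundary of any continuous extension with square-integrable connection. Second, we deduce that a maximal non-vacuum flow obeying the maximum principle for the twists has no such extension if its twist has no zero initially. This condition is open and dense, and the exponent two is optimal. Third, we reach the same conclusion for collisionless matter under a positivity condition, and we prove Lipschitz inextendibility, with no condition on the twist, for fluid and kinetic matter without vacuum regions.

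## 1. Introduction

### 1.1 The future boundary of a torus-symmetric spacetime

**The problem.** Le Floch and LeFloch [14, 15] developed a finite-energy theory of the Einstein–Euler equations with $\mathbb T^2$ symmetry on $\mathbb T^3$, following work in Gowdy symmetry [12, 16]. The time function is, up to a sign, the area $r$ of the symmetry orbits. Their existence theorem [14, Theorem 1.1] provides future developments that end in one of three ways:

- $r\to+\infty$;
- $r\to0$;
- $r$ has a positive limit and the conformal length of the quotient circle tends to zero.

We call such developments *maximal*. The estimates of [15] propagate finite energy up to any earlier time.

These results do not say whether the spacetime itself ends there. Flat Kasner spacetimes realize both of the last two alternatives and extend smoothly across a Cauchy horizon. Penrose's strong cosmic censorship conjecture asserts that this failure of determinism is exceptional. For fluids, excluding $C^2$ extensions would say little, since the evolution continues through shocks. The relevant formulation is Christodoulou's [5]: *generically, there is no continuous extension with square-integrable connection.*

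**Earlier work.** In vacuum, the $C^2$ formulation was proved for polarized Gowdy spacetimes by Chruściel, Isenberg and Moncrief [6], and for $\mathbb T^3$-Gowdy spacetimes by Ringström [19]; see [25] for the topology $\mathbb S^3$. These proofs use asymptotic expansions at the singularity, whereas twisted solutions are expected to oscillate indefinitely [2].

Dafermos and Rendall [8, 9] avoided asymptotics by extending the Killing fields to a hypothetical horizon. They proved the $C^2$ formulation for $\mathbb T^2$-symmetric collisionless matter, and Smulevici [22] included a positive cosmological constant. This method needs continuous curvature and, in the contracting regime, the Vlasov field.

Below $C^2$ regularity, we mention Sbierski's methods [20, 21], the results of Luk–Sbierski [17] and Cameron–Sbierski [3] on weak null singularities, and the preprint [18] on Christodoulou's formulation near Kerr. We know of no earlier censorship theorem for general torus-symmetric fluids, at any regularity.

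### 1.2 Inextendibility of Einstein–matter areal flows

**Main results.** An *$H^1$ extension* has a metric in $C^0\cap H^1_{\rm loc}$; precise definitions are in Section 2. A finite-energy Einstein–Euler flow is called *admissible* if it satisfies one of the two entropy formulations of [15] and the maximum principle for the twists, (4.1) below.

**Theorem 1.1 (Strong cosmic censorship for Einstein–Euler areal flows).** *Consider the Einstein–Euler system with $\mathbb T^2$ symmetry on $\mathbb T^3$ and a pressure law satisfying (2.7). Prescribe finite-energy initial data with positive total particle number.*

- ***Inextendibility.*** *If the twist vector has no zero on the initial hypersurface, then no maximal admissible development has an $H^1$ future extension.*
- ***Genericity.*** *This condition is open and dense. More precisely, adding a constant $c\in\mathbb R^2$ to the Killing twists of any data set gives another data set, and the condition fails only for $c$ on a compact curve of finite length.*
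- ***Optimality.*** *For every $q<2$, there are an isothermal pressure law and smooth data satisfying these assumptions whose development has a future extension in $C^0\cap W^{1,q}_{\rm loc}$.*

**Theorem 1.2 (Collisionless matter).** *Consider a maximal areal flow with $C^2$ metric solving the Einstein–Vlasov system with $\Lambda\ge0$. Suppose that, for some $\delta>0$, the distribution function is positive almost everywhere on the part of the mass shell where the Killing momenta have norm less than $\delta$. Then the flow has no smoothly embedded $H^1$ future extension.*

**Theorem 1.3 (Matter without vacuum regions).** *Consider a maximal areal flow with locally Lipschitz metric satisfying $G=T$ and $\operatorname{div}T=0$ in the sense of distributions. If it carries a particle current that vanishes on no open set, then it has no Lipschitz future extension.*

Theorem 1.3 covers perfect fluids, dust and kinetic matter, including the Gowdy subclass. It replaces $C^2$ by Lipschitz regularity in [9, Theorem 4.1], under a weaker assumption on the matter. Consequences for Navier–Stokes and vacuum flows are given in Corollary 4.3.

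**Scope.** We do not address existence or uniqueness of weak solutions. The theorems apply to every development with the stated properties. The maximum principle (4.1) holds for regular flows, for a broad class of flows with shocks, and for their limits (Proposition 4.2). For a general finite-energy solution it is an admissibility requirement.

**Method.** Einstein's equations give a bound for $\int|K|^2dV$, where $K$ is the twist vector. In a rough extension, we show that the Killing fields remain bounded along many curves reaching the boundary. Along these curves, transport of the twists gives $|K|\gtrsim1/r$. On the other hand, square-integrability of the connection forces $r$ to vanish so quickly that $\int r^{-2}dV=\infty$ there.

### 1.3 Organization of the paper

Part I contains the tools: Section 2 derives spacetime estimates and constructs a boundary chart, and Section 3 controls the Killing fields in that chart. Part II proves the three theorems in Sections 4, 5 and 6. Section 7 lists open questions, and Appendix A contains the example showing optimality.

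# Part I. Areal flows and their extensions

## 2. Geometry, matter, and spacetime estimates

### 2.1 Areal flows

**Metric variables.** We use the gauge of [15, Sections 2 and 3]. Let $M=(t_0,t_*)\times\mathbb T^3$, where either $0<t_0<t_*\le\infty$ (expanding regime) or $t_0<t_*\le0$ (contracting regime). The field $\partial_t$ is future-directed and $r=|t|$. In coordinates $(x,y^2,y^3)$ of period one,

$$g=\Omega^2(-dt^2+\lambda^2dx^2)+\gamma_{ab}\theta^a\theta^b,\qquad \gamma=r\begin{pmatrix}e^P&e^PQ\\ e^PQ&e^PQ^2+e^{-P}\end{pmatrix},\tag{2.1}$$

where $\theta^a=dy^a+H^adx$ and all coefficients depend on $(t,x)$ only. The Killing fields are $X_a=\partial/\partial y^a$, and $X_\xi=\xi^aX_a$ for $\xi\in\mathbb R^2$. We set

$$e_0=\Omega^{-1}\partial_t,\qquad e_1=(\Omega\lambda)^{-1}(\partial_x-H^aX_a),\qquad L_i=\big(e_i(P)^2+e^{2P}e_i(Q)^2\big)^{1/2},$$

and $E=\frac12(L_0^2+L_1^2)$. The *twist vector* and the *Killing twists* are

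$$K=\Omega^{-2}\lambda^{-1}(\partial_tH^a)X_a,\qquad \widetilde K_a=r\,g(K,X_a).\tag{2.2}$$

We write $|K|$ for the $g$-length of $K$, and $\omega=(r\Omega)^{-1}$ for the Lorentzian length of $\nabla\log r$. The volume forms of $M$ and of its time slices are $dV=r\Omega^2\lambda\,dt\,dx\,dy$ and $d\Sigma=r\Omega\lambda\,dx\,dy$. Matrix traces satisfy $\operatorname{tr}\gamma^{-1}=r^{-2}\operatorname{tr}\gamma$.

**Field equations.** Let $T$ be an invariant stress tensor satisfying the dominant energy condition, and put $T_{ij}=T(e_i,e_j)$. Einstein's equations give [15, Sections 3.1 and 6.1]

$$\partial_r\log\lambda=r\Omega^2\big(T_{00}-T_{11}+\tfrac12|K|^2\big),\tag{2.3}$$

$$\partial_r\log(\Omega^2\lambda)=-\frac1{2r}+r\Omega^2(T_{00}+T_{11}+E),\tag{2.4}$$

$$|\partial_x\log\Omega|\le\tfrac12 r\Omega^2\lambda\,(2T_{00}+E).\tag{2.5}$$

The conformal length and the energy of a slice are

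$$\mathcal L=\int\lambda\,dx,\qquad \mathcal E=\int\big(2T_{00}+E+\tfrac12|K|^2\big)\Omega\,d\Sigma .$$

**Definition 2.1.** An *areal flow* is a pair $(g,T)$ as above satisfying (2.3)–(2.5) weakly, with the following properties.

- On $(t_0,t_1)\times\mathbb T^3$, for each $t_1<t_*$, the functions $\log\Omega,\log\lambda,P,Q,H^a$ are bounded and $T_{00},E,|K|^2$ are integrable.
- If $t_*<0$, then $\mathcal E$ is bounded on $(t_0,t_*)$.

The flow is *maximal* if $t_*=+\infty$, or $t_*=0$, or $t_*<0$ and $\mathcal L\to0$ as $t\to t_*$.

The finite-energy flows of [15], in the gauge $\lambda(t_0,\cdot)=1$, are areal flows. Indeed, $r\mathcal E+\frac32\mathcal L$ is non-increasing in the contracting regime [15, Section 8.2]. This holds for any matter satisfying the dominant energy condition and the energy inequality.

**Definition 2.2.** A *particle current* is an invariant, locally integrable, future causal vector field $N$ with $\operatorname{div}N\ge0$ such that, for some constant $C$ and all future timelike vectors $v,v'$,

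$$g(N,v)^2\le C\,T(v,v)\Big(1+\frac{T(v,v')}{|g(v,v')|}\Big).\tag{2.6}$$

We write $N^0=-g(N,e_0)$.

**Examples.** For perfect fluids we assume, as in [15],

$$p(0)=0,\qquad 0<p'(\mu)<1\quad(\mu>0),\qquad \lim_{\mu\to\infty}p'(\mu)\in(0,1).\tag{2.7}$$

Here $N=nu$, with $dn/n=d\mu/(\mu+p)$. Since $|g(v,v')|\le2g(u,v)g(u,v')$, we have

$$T(v,v)\ge\mu\,g(u,v)^2,\qquad T(v,v')\ge\tfrac12(\mu-p)|g(v,v')|.$$

Moreover $n^2\le C\mu$ for $\mu\le1$, while $n\le C\mu\le C'(\mu-p)$ for $\mu\ge1$. This proves (2.6).

For kinetic matter, $N=\int fu\,du$ and $T=\int f\,u^\flat\otimes u^\flat\,du$, with integration over the unit mass shell. Then (2.6) follows from $g(N,v)^2\le T(v,v)\int f\,du$ and $|g(v,v')|\int f\,du\le2T(v,v')$. The same argument covers dust, and a term $-\Lambda g$ with $\Lambda\ge0$ may be added to $T$.

### 2.2 Estimates up to the singularity

Let $S_\rho=\{\rho/2<r<\rho\}$. Constants $c,C>0$ may depend on the flow, and later on the extension, but never on $\rho$.

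**Lemma 2.3 (Spacetime integrals).** *Every contracting areal flow satisfies*

$$\int_M\big(T_{00}-T_{11}+|K|^2\big)dV+\int_M(T_{00}+T_{11})\,\Omega^2\operatorname{tr}\gamma\,dV\le C,\tag{2.8}$$

$$\int_{S_\rho}\big(\omega^2+\operatorname{tr}\gamma^{-1}\big)dV\le C,\qquad \operatorname{vol}\{r<\rho\}\le C\rho^{3/2}.\tag{2.9}$$

*Proof.* By (2.3), $\lambda$ is non-decreasing in $r$, hence bounded. Integrating $\partial_r\lambda$ bounds the first integral in (2.8). The bound for $\omega$ follows from $\omega^2dV=\lambda r^{-1}dr\,dx\,dy$. By (2.4), $r^{1/2}\Omega^2\lambda$ is also non-decreasing in $r$, which gives the volume bound.

We next use a monotone quantity of the type found in [1, 13]. For $a=2,3$, the function $\log(\gamma_{aa}/r)$ has unit gradient for the metric $dP^2+e^{2P}dQ^2$. Its $r$-derivative is therefore at least $-\Omega L_0$, and (2.4) yields

$$\partial_r\log(\Omega^2\lambda\gamma_{aa})\ge\frac{(1-r\Omega L_0)^2}{2r}+r\Omega^2(T_{00}+T_{11}).$$

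Thus $\Omega^2\lambda\operatorname{tr}\gamma\le C$, that is, $\operatorname{tr}\gamma^{-1}dV\le Cr^{-1}dr\,dx\,dy$. Multiplying the inequality by $\Omega^2\lambda\gamma_{aa}$ and integrating bounds the second integral in (2.8). ∎

In the next lemma, matter bounds the lapse. A related argument for collisionless matter is due to Weaver [24].

**Lemma 2.4 (Collapse at positive area).** *Suppose that $r_*=|t_*|>0$ in the contracting regime, that $\mathcal L\to0$, and that the flow carries a non-zero particle current. Then $\operatorname{vol}\{r<r_*+\rho\}\le C\rho^2$.*

*Proof.* The particle number $\int N^0d\Sigma$ is non-decreasing, hence bounded away from zero near $t_*$. The slices have bounded volume, since $\lambda$ and $\Omega^2\lambda$ are bounded. Taking $v=v'=e_0$ in (2.6) gives $N^0\le C(T_{00}^{1/2}+T_{00})$. Therefore $\int T_{00}\,d\Sigma\ge c$ near $t_*$.

Since $\mathcal E$ is bounded, so is $\min_x\Omega$. By (2.5), the oscillation of $\log\Omega$ on a slice is at most $\mathcal E/2$, so $\Omega\le C$. Finally, (2.3) gives $d\mathcal L/dr\le\mathcal E$, hence $\mathcal L\le C(r-r_*)$. Integrating $dV$ proves the claim. ∎

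### 2.3 Extensions and boundary charts

**Definition 2.5.** An *$H^1$ future extension* is a time-oriented four-manifold $(\widetilde M,\widetilde g)$, with a Lorentzian metric in $C^0\cap H^1_{\rm loc}$, together with a locally bi-Lipschitz isometric embedding of $M$ preserving the time orientation. Identifying $M$ with its image, we require that:

- in the charts of $\widetilde M$, the fields $X_a$ belong to $H^1_{\rm loc}(M)$ and satisfy Killing's equation in $M$;
- some future timelike $C^1$ curve $\mathsf c:[-1,0]\to\widetilde M$ has $\mathsf c([-1,0))\subset M$ and $\mathsf c(0)\notin M$.

The extension is *Lipschitz* if $\widetilde g$ is locally Lipschitz and the embedding is $C^{1,1}_{\rm loc}$.

The first requirement concerns only the interior of $M$. It is automatic for smooth or $C^{1,1}_{\rm loc}$ embeddings. We allow rougher embeddings because areal coordinates need not be the most regular coordinates of a weak solution.

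The following lemma adapts the boundary charts of [20]. We denote the Christoffel symbols of $\widetilde g$ by $\Gamma$.

**Lemma 2.6 (Boundary chart).** *Given an $H^1$ future extension and $\epsilon>0$, there are coordinates $z=(z^0,\bar z)$ on $B=\{|z|<10\}$ and a $2$-Lipschitz function $h$, with $h(0)=0$, such that:*

- *$\widetilde g$ and its inverse are bounded, $\partial_0$ is uniformly future timelike, and $\|\Gamma\|_{L^2(B)}\le\epsilon$;*
- *$B\cap\{z^0<h(\bar z)\}$ is contained in $M$, and the graph of $h$ is disjoint from $M$;*
- *$t\to t_*$ as the graph is approached from below.*

*Proof.* Center coordinates at $\mathsf c(0)$ so that $\widetilde g(0)$ is the Minkowski metric and $\dot{\mathsf c}(0)$ is parallel to $\partial_0$. Near the origin the cone $\mathcal C=\{v^0\ge2|\bar v|\}$ is timelike, so $t$ is non-decreasing in its directions. Fix $o=\mathsf c(-s_0)$ close to the origin and set $\Diamond(z)=(o+\mathcal C)\cap(z-\mathcal C)$.

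We claim that $\Diamond(z_1)\subset M$ whenever $(z_s)_{0\le s\le1}$ is a piecewise $C^1$ curve in $M$, starting at $o$, with tangent in $\operatorname{int}\mathcal C$. The set of $s$ with $\Diamond(z_s)\subset M$ is a relatively open interval containing $0$. If it contains $[0,s)$, the corresponding diamonds lie in the compact set $\{t(o)\le t\le t(z_s)\}\subset M$. So does the closure $\Diamond(z_s)$ of their union, and the claim follows.

Consider the set of $z\in o+\operatorname{int}\mathcal C$ with $\Diamond(z)\subset M$. It is open, it is a past set for $\mathcal C$, and it contains $\mathsf c((-s_0,0))$ but not the origin. Near the origin it is therefore the strict subgraph of a $2$-Lipschitz function $h$ with $h(0)=0$. By the claim, no point of the graph lies in $M$. Since $t\ge t(o)$ below the graph and closed time slabs are compact, $t\to t_*$ at the graph.

Finally, $\ell^{-2}\int_{B_\ell(z)}|\Gamma|^2\to0$ as $\ell\to0$ for all $z$ outside a set of zero two-dimensional Hausdorff measure [11, Section 2.4.3]. The graph is three-dimensional, so it contains such a point. We center the coordinates there and dilate them. ∎

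From now on, norms of tensors in this chart are Euclidean, except for $|K|$. We let $W$ be the unit vector proportional to $\partial_0$, and set

$$\mathcal O_s=\{|\bar z|<s,\ -3s<z^0<h(\bar z)\}\quad(0<s\le1),\qquad\mathcal O=\mathcal O_1.$$

These are Lipschitz domains in $M$, on which $dV$ and $dz$ are comparable. The base of $\mathcal O$ is relatively compact in $M$, so every vertical segment of $\mathcal O$ crosses all sufficiently late time slices.

## 3. Killing fields at the boundary of an extension

### 3.1 A Harnack-type version of Korn's inequality

**The difficulty.** For the covector $Y=X_a^\flat$, Killing's equation gives

$$|\operatorname{sym}\partial Y|\le\mathsf a\,|Y|,\qquad \mathsf a=|\Gamma|.\tag{3.1}$$

Absorbing the right-hand side by the inequalities of Korn and Sobolev would require $\mathsf a\in L^4$, and we have only $\mathsf a\in L^2$. We instead truncate the projections $Y\cdot v$ and average over $v$, which removes the factor $|Y|$. Such truncations appear in Dal Maso's work [10], and slicing along the edges of a simplex is used by Chambolle, Conti and Francfort [4].

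Let $D=\{-1<z^0<-2|\bar z|\}$. The constants in this subsection are universal.

**Lemma 3.1.** *There is $\vartheta\in(0,1)$ with the following property. Let $Y\in W^{1,1}(D;\mathbb R^4)$ satisfy $|\operatorname{sym}\partial Y|\le\mathsf a|Y|$, and suppose that $|Y|\le\vartheta$ on at least half of $D$. Then some affine map $Z$ satisfies*

$$\int_D\min(|Y-Z|,1)\,dz\le C\beta,\qquad\beta=\int_D\mathsf a\,dz.$$

*Proof.* Let $\Theta$ be the truncation to $[-1,1]$. For a unit vector $v$,

$$|v\cdot\partial\,\Theta(Y\cdot v)|\le\mathsf a\,|Y|\,\mathbf 1_{\{|Y\cdot v|\le1\}}.$$

The set $\{v\in\mathbb S^3:|Y\cdot v|\le1\}$ has measure at most $C/|Y|$. Hence the integral of the left-hand side over $D\times\mathbb S^3$ is at most $C\beta$. Put

$$\Delta(z,z')=|\Theta(Y(z)\cdot v)-\Theta(Y(z')\cdot v)|,\qquad v=\frac{z-z'}{|z-z'|}.$$

Integrating along segments of the convex set $D$ gives $\iint_{D\times D}\Delta\le C\beta$.

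A fixed proportion of all five-tuples in $D$ lie in $\{|Y|\le\vartheta\}$ and span a simplex of volume at least $c$. By averaging, one of them, $(z_0,\dots,z_4)$, also satisfies

$$\sum_{i\ne j}\Delta(z_i,z_j)+\sum_i\int_D\Delta(z,z_i)\,dz\le C\beta.$$

Let $Z$ be affine with $Z(z_i)=Y(z_i)$. For small $\vartheta$ we have $|Z|\le\frac12$ on $D$. The truncation is inactive at the vertices, so the quadratic form $\operatorname{sym}\partial Z$ is $O(\beta)$ on all ten edges. By polarization, $|\operatorname{sym}\partial Z|\le C\beta$.

For $z\in D$, let $v_i=(z-z_i)/|z-z_i|$. Then $Y(z_i)\cdot v_i=Z(z)\cdot v_i+O(\beta)$, and so

$$\min\big(|(Y-Z)(z)\cdot v_i|,\tfrac12\big)\le|\Theta(Y(z)\cdot v_i)-Z(z)\cdot v_i|\le\Delta(z,z_i)+C\beta.$$

Each edge $z_i-z_j$ is a combination of $v_i,v_j$ with bounded coefficients. Hence $|w|\le C\max_i|w\cdot v_i|$ for every vector $w$. Integration in $z$ completes the proof. ∎

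**Proposition 3.2 (Pointwise bound).** *There are $\eta,\kappa>0$ with the following property. Let $Y$ be of class $W^{1,1}$ near $\overline D$, satisfy $|\operatorname{sym}\partial Y|\le\mathsf a|Y|$, and have a Lebesgue point at $0$. If $|Y|\le\kappa$ on at least half of $D$ and $\int_D\mathsf a\,|z|^{-3}dz\le\eta$, then $|Y(0)|\le1$.*

*Proof.* The sets $D_k=2^{-k}D$ are nested, and the numbers $\beta_k=8^k\int_{D_k}\mathsf a$ satisfy $\sum_k\beta_k\le C\eta$. We use an elementary fact: if $Z$ is affine and $D'$ fills at least half of $D$, then

$$\min\big(\sup_D|Z|,1\big)\le C\int_{D'}\min(|Z|,1).\tag{3.2}$$

We show by induction that $|Y|\le\vartheta$ on at least half of each $D_k$. Whenever this holds, the rescaled Lemma 3.1 provides an affine map $Z_k$ with

$$|D_k|^{-1}\int_{D_k}\min(|Y-Z_k|,1)\le C\beta_k.\tag{3.3}$$

The assertion holds for $k=0$ if $\kappa\le\vartheta$. Suppose it holds up to $k$. For small $\kappa$ and $\eta$, (3.2) and (3.3) give

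$$\sup_{D_0}|Z_0|\le C(\kappa+\beta_0),\qquad\sup_{D_{i+1}}|Z_{i+1}-Z_i|\le C(\beta_i+\beta_{i+1})\quad(i<k).$$

Thus $\sup_{D_k}|Z_k|\le C(\kappa+\eta)\le\vartheta/2$, with $C$ independent of $k$. By (3.3), the set $D_k\cap\{|Y|>\vartheta\}$ has measure at most $C\eta|D_k|/\vartheta$. For small $\eta$ this is less than $|D_{k+1}|/2$, which closes the induction. Since $0$ is a Lebesgue point, $|Y(0)|\le\vartheta$. ∎

### 3.2 Control of the Killing fields and of the orbit area

Let $F_a=\frac12dX_a^\flat=\nabla X_a^\flat$, $F_\xi=\xi^aF_a$, and $|F|=|F_2|+|F_3|$.

**Proposition 3.3 (Killing fields up to the boundary).** *If $\epsilon$ is small in Lemma 2.6, there are a function $U\in H^1(B)$ and a set $\mathsf A\subset\{|\bar z|<\frac12\}$ of positive measure such that:*

- *on $\mathcal G=\mathcal O\cap\{U<2\}$ the fields $X_a$ are essentially bounded, and $F\in L^2(\mathcal G)$;*
- *$U<1$ almost everywhere on $\mathcal A=\{z\in\mathcal O:\bar z\in\mathsf A\}$.*

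*Proof.* Set

$$U(z)=3\eta^{-1}\int_B|\Gamma(z')|\,|z-z'|^{-3}dz'.$$

The theorems of Plancherel and Sobolev give $\|\partial U\|_{L^2}+\|U\|_{L^4}\le C\epsilon$, with $C$ universal. Hence $\int_{|\bar z|<1}\sup_{|z^0|\le3}U^2\,d\bar z\le C\epsilon^2$, which provides $\mathsf A$.

For $z\in\mathcal O$, the cone $z+D$ lies below the graph, and half of its volume lies at a fixed positive distance from the graph. On that part $Y=X_a^\flat$ is bounded, uniformly in $z$. By (3.1), Proposition 3.2 applies to a fixed multiple of $Y$ and shows that $|Y|\le C$ almost everywhere on $\mathcal O\cap\{U\le3\}$.

Choose a Lipschitz function $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Then $\chi(U)Y$ is bounded and

$$|\operatorname{sym}\partial(\chi(U)Y)|\le C(|\Gamma|+|\partial U|)\in L^2(\mathcal O).$$

On a bounded Lipschitz domain, an $L^2$ field with symmetric gradient in $L^2$ belongs to $H^1$, by Korn's theorem [7, Section 6.15]. Thus $\chi(U)Y\in H^1(\mathcal O)$, and $\partial Y\in L^2(\mathcal G)$. ∎

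No field equation was used in this proposition. The next lemma converts it into information on $r$. Its second inequality gains a factor $r$ over the first, at the cost of two terms controlled by Lemma 2.3.

For a future unit timelike vector $v$, put $j_a=g(v,X_a)$, and let $j^\perp$ be the rotation of $j\in\mathbb R^2$ by a right angle. We can write

$$v=\cosh\alpha\;e_0'+\sinh\alpha\;X_\xi,\qquad\alpha\ge0,\tag{3.4}$$

where $(e_0',e_1')$ is an orthonormal frame normal to the orbit and $(\xi,\zeta)$ is a $\gamma$-orthonormal basis of $\mathbb R^2$. Since $j\cdot\xi=\sinh\alpha$, $j\cdot\zeta=0$ and $|\xi\wedge\zeta|=1/r$, we have

$$j^\perp=\pm r\sinh\alpha\;\zeta,\qquad r^2\sinh^2\alpha=\gamma(j^\perp,j^\perp).\tag{3.5}$$

**Lemma 3.4 (Derivatives of the area).** *At almost every point of $\mathcal G$, every future unit timelike vector with $|v|\le b$ satisfies*

$$|v(r^2)|\le C_b|F|,\qquad |v(r)|\le C_b\big(\omega+|K|+|F|\big).\tag{3.6}$$

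*Proof.* Exterior differentiation commutes with bi-Lipschitz changes of coordinates, so we may compute $F_a$ from (2.1):

$$2F_a=d\gamma_{ab}\wedge\theta^b+g(K,X_a)\,e^0\wedge e^1.$$

In particular $v(\gamma_{ab})=2F_a(v,X_b)$. Since $r^2=\det\gamma$ and the $X_a$ are bounded, the first inequality follows. The same formula gives

$$e_1'(\log r)=F_\xi(e_1',X_\xi)+F_\zeta(e_1',X_\zeta),\qquad|F_\xi(e_1',e_0')|\le\tfrac12|K|.$$

Let $v'=\sinh\alpha\,e_0'+\cosh\alpha\,X_\xi$. The frame $(v,v',e_1',X_\zeta)$ is orthonormal and $v$ is bounded, so all four vectors are bounded. From

$$\cosh\alpha\,F_\xi(e_1',X_\xi)=F_\xi(e_1',v')-\sinh\alpha\,F_\xi(e_1',e_0')$$

we obtain

$$\cosh\alpha\,|e_1'(\log r)|\le\sinh\alpha\,|K|+C_b\big(|\xi|+\cosh\alpha\,|\zeta|\big)|F|.$$

Since $e_0'(\log r)^2-e_1'(\log r)^2=\omega^2$ and $v(r)=\cosh\alpha\,e_0'(r)$, it follows that

$$|v(r)|\le r\cosh\alpha\,(\omega+|K|)+C_b\,r\big(|\xi|+\cosh\alpha\,|\zeta|\big)|F|.$$

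The quantities $\gamma$, $r$ and $j$ are bounded, and $r|\xi|,\,r|\zeta|\le(\operatorname{tr}\gamma)^{1/2}$. By (3.5), $r\sinh\alpha$ and $r\sinh\alpha\,|\zeta|=|j|$ are bounded too. This proves the second inequality. ∎

# Part II. Inextendibility of maximal areal flows

## 4. Einstein–Euler areal flows

### 4.1 A criterion for general matter

**Proposition 4.1.** *A maximal areal flow has no $H^1$ future extension in each of the following cases:*

1. *$t_*=+\infty$;*
2. *$t_*<0$ and the flow carries a non-zero particle current;*
3. *$t_*=0$ and $|\widetilde K|\ge c>0$ almost everywhere.*

*Proof.* Suppose that an extension exists, and take $\mathcal A$ from Proposition 3.3.

*Case 1.* The function $r^2=\det\gamma$ is bounded on $\mathcal A$, yet it tends to infinity along every vertical segment.

*Case 2.* Let $\mathcal A_\rho=\mathcal A\cap\{r<r_*+\rho\}$, with $\rho$ small. We integrate along vertical segments and use (3.6) and Lemma 2.4:

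$$2r_*|\mathsf A|\,\rho\le\int_{\mathcal A_\rho}|\partial_0(r^2)|\,dz\le C\rho\,\|F\|_{L^2(\mathcal A_\rho)}.$$

The last norm tends to zero with $\rho$, a contradiction.

*Case 3.* On $\mathcal A$, (2.2) gives $|\widetilde K|\le r|K|(\operatorname{tr}\gamma)^{1/2}\le Cr|K|$. Hence $1/r\le C|K|$ there. For small $\rho$, (3.6) yields

$$|\mathsf A|\log2=\int_{\mathcal A\cap S_\rho}\frac{|\partial_0r|}{r}\,dz\le C\,\|K\|_{L^2(S_\rho)}\,\big\|\omega+|K|+|F|\big\|_{L^2(\mathcal A\cap S_\rho)}.$$

The last factor is bounded by (2.8), (2.9) and Proposition 3.3. The first norm tends to zero by (2.8). This is again a contradiction. ∎

### 4.2 Transport of the twists and genericity

**The maximum principle.** Let $\mathcal K=\widetilde K(t_0,\mathbb S^1)$. For finite-energy data, $\widetilde K(t_0,\cdot)$ is absolutely continuous, so $\mathcal K\subset\mathbb R^2$ is a compact curve of finite length. The *maximum principle for the twists* is the property

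$$\widetilde K(t,x)\in\mathcal K\quad\text{for almost every }(t,x).\tag{4.1}$$

For a perfect fluid with coordinate velocity $\mathrm v$ in the $x$-direction, Einstein's equations give [15, Section 7.1]

$$\partial_x\widetilde K_a=2r\Omega\lambda\,T(e_0,X_a),\qquad\partial_t\widetilde K+\mathrm v\,\partial_x\widetilde K=0.\tag{4.2}$$

**Proposition 4.2.** *Property (4.1) holds for:*

1. *regular flows with positive density, for the Einstein–Euler system and the two torus-adapted Einstein–Navier–Stokes systems of [15];*
2. *weak Einstein–Euler flows admitting a function $\sigma$ such that, on each slab $(t_0,t_1)\times\mathbb S^1$ with $t_1<t_*$,*
$$\sigma\in L^2,\qquad|\partial_x\widetilde K|\le C\sigma,\qquad\partial_t\sigma+\partial_x(\mathrm v\sigma)\le0;$$
3. *limits of flows satisfying (4.1), when $\widetilde K$ converges almost everywhere and the initial twists converge uniformly.*

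The choice $\sigma=r\Omega\lambda N^0$ in the second item covers all locally bounded weak solutions with conserved particle number and bounded parallel momentum per particle. Shocks and vacuum are allowed. The third item is suited to vanishing-viscosity limits.

*Proof.* The first item is proved in [15, Section 7]. The third holds because $\mathcal K$ is closed.

For the second, choose a smooth function $\Psi\ge0$ on $\mathbb R^2$ with bounded gradient and zero set $\mathcal K$. By (4.2), $w=\Psi(\widetilde K)$ belongs to $H^1$, vanishes at $t_0$, and satisfies $\partial_tw+\mathrm v\partial_xw=0$ and $|\partial w|\le C\sigma$. We test the inequality for $\sigma$ with the non-negative $H^1_0$ function $(t_1-t)w$ and obtain $\iint\sigma w\le0$. Thus $\sigma w=0$ almost everywhere. It follows that $\partial(w^2)=0$, and so $w=0$. ∎

*Proof of Theorem 1.1.* Both entropy formulations give $\operatorname{div}N\ge0$, so the fluid provides a non-zero particle current. If $0\notin\mathcal K$, then (4.1) gives $|\widetilde K|\ge\operatorname{dist}(0,\mathcal K)>0$. Proposition 4.1 therefore covers all three ways in which a maximal flow can end.

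The constraints on an areal slice are the lapse constraint and the first equation in (4.2), together with the periodicity of $P,Q$ [15, Section 3.1]. The twists enter them only through $\partial_x\widetilde K$. (The Hamiltonian constraint only determines $\partial_t(\Omega\lambda)$.) We may therefore replace $\widetilde K$ by $\widetilde K+c$ and keep all other areal data. The new twist has a zero exactly when $c\in-\mathcal K$. This set has measure zero, which proves density. Openness holds because the norm of the data controls $\widetilde K$ uniformly.

Optimality is proved in Appendix A. ∎

**Corollary 4.3 (Other matter models).**

- *The inextendibility statement of Theorem 1.1 holds for maximal regular flows with positive density of either torus-adapted Einstein–Navier–Stokes system of [15], provided $(T_\chi,\mathbb N_\chi)$ satisfies Definition 2.2.*
- *The maximal globally hyperbolic development of smooth $\mathbb T^2$-symmetric vacuum data on $\mathbb T^3$ with non-zero twist has no $H^1$ extension to the future or the past, unless it is flat.*

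*Proof.* The first assertion follows from Propositions 4.1 and 4.2. In vacuum $\widetilde K$ is constant, and a non-flat maximal development is covered by areal coordinates with $r\in(0,\infty)$ [1, 13]. We apply cases 1 and 3 of Proposition 4.1 to its two ends. ∎

## 5. Einstein–Vlasov areal flows

We prove Theorem 1.2. The distribution function $f$ and the Killing momenta $j$ are constant along unit timelike geodesics. By Proposition 4.1 we may assume that $t_*=0$. (For compactly supported $f\not\equiv0$, this is the only contracting case [23, 24].) Suppose that an extension exists. As in [9], we follow particles with small Killing momenta.

**Step 1: geodesics reaching the boundary.** At a point of $\mathcal A$, decompose $W$ as in (3.4) and replace $\alpha$ by $\max(\alpha-\ell,0)$. The resulting vector $v$ has $|g(v,W)|\le\cosh\ell$ and $|j(v)|\le e^{-\ell}|j(W)|$. Taking $\ell$ large, we find $b$ such that $\{|v|<b,\ |j|<\delta\}$ has measure at least $c$ in the mass shell over almost every point of $\mathcal A$.

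Let $\mathcal Q_\rho$ consist of these vectors over $\mathcal A\cap\{r=\rho\}$, with the flux measure $d\pi=|g(v,e_0)|\,dv\,d\Sigma$. For $|v|<b$, the measure $|g(v,e_0)|\,d\Sigma$ is comparable to $d\bar z$. Hence $\pi(\mathcal Q_\rho)\ge c$ for almost every small $\rho$.

Follow each of these geodesics $\mathsf c(s)$ as long as it stays in $\mathcal O$ with $|\dot{\mathsf c}|<2b$. Liouville's theorem gives, for $\varphi\ge0$,

$$\int_{\mathcal Q_\rho}\int\varphi(\mathsf c(s))\,ds\,d\pi\le C\int_{\mathcal O\cap\{r<\rho\}}\varphi\,dV.\tag{5.1}$$

For $\varphi=1+|\Gamma|+|\partial U|$, the right-hand side tends to zero with $\rho$. The integral of this $\varphi$ along a geodesic controls the changes in position, in velocity and in $U$, the last being absolutely continuous along almost every geodesic. We can therefore fix $\rho$ so that a family of positive measure stays in $\mathcal G$, with $|\dot{\mathsf c}|<2b$, until it reaches the graph at a finite proper time $s_*$.

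**Step 2: choice of one geodesic.** We use (3.4) for $v=\dot{\mathsf c}$. Since $T_{00}-T_{11}\ge\int f\cosh^2\alpha\,dv$, the bound (2.8) and Liouville's theorem show that $\int\cosh^2\alpha\,ds$ is finite along almost every geodesic with $f>0$. Together with (5.1) and Lemma 2.3, this gives, for almost every geodesic of our family, $j\neq0$ and

$$\int_0^{s_*}\big(\cosh^2\alpha+|K|^2+|F|^2+r^{-1}\big)ds<\infty.\tag{5.2}$$

Let $s_k$ be the time at which $r=2^{-k}\rho$. By (2.9), (5.1) and Fatou's lemma, almost every geodesic of the family also has a constant $C'$ such that

$$\int_0^{s_k}\big(\omega^2+\operatorname{tr}\gamma^{-1}\big)ds\le C'k\quad\text{for infinitely many }k.\tag{5.3}$$

We fix such a geodesic, along which (3.6) also holds almost everywhere.

**Step 3: contradiction.** For $k$ as in (5.3), the inequality (3.6) gives

$$(k\log2)^2\le\int_0^{s_k}\dot r^2ds\int_0^{s_k}r^{-2}ds\le Ck\int_0^{s_k}r^{-2}ds.$$

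Hence $\int_0^{s_*}r^{-2}ds=\infty$.

By (3.5), $m=r\sinh\alpha$ is the length of the fixed Killing field $X_{j^\perp}=\pm mX_\zeta$. Thus $|\dot m|=|F_{j^\perp}(\dot{\mathsf c},X_\zeta)|\le C|F|$, and $m\in H^1(0,s_*)$. Since $\int m^2r^{-2}ds<\infty$ by (5.2), we must have $m(s_*)=0$. The Cauchy–Schwarz inequality then gives $m(s)^2=o(s_*-s)$.

Finally, $\operatorname{tr}\gamma^{-1}\ge|j|^2/m^2$, and $s_*-s_k\le C2^{-k}$ because $\int r^{-1}ds<\infty$. Therefore $k^{-1}\int_0^{s_k}\operatorname{tr}\gamma^{-1}ds\to\infty$. This contradicts (5.3). ∎

## 6. Lipschitz extensions and the particle flux

We prove Theorem 1.3. Again we may assume that $t_*=0$. Given a Lipschitz extension, we show that the particle flux through the boundary chart both tends to zero and stays bounded below.

**Step 1: the Killing fields are Lipschitz.** This step is close in spirit to Sbierski's bounds for parallel transport [21]. After a dilation around any point of the graph, $\|\Gamma\|_{L^\infty}\le\epsilon$. Then $U<1$ everywhere, and $X=X_a$ is bounded on $\mathcal O$. Its flow $\Phi_s$ stays in $M$ and so cannot cross the graph. It therefore maps $\mathcal O_{1/2}$ into $\mathcal O$ for $0\le s\le s_0$, with some $s_0>0$.

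Since $\Phi_s$ is an isometry,

$$\partial_i\partial_j\Phi_s^k=\Gamma^l_{ij}\,\partial_l\Phi_s^k-\Gamma^k_{lm}(\Phi_s)\,\partial_i\Phi_s^l\,\partial_j\Phi_s^m.$$

Thus $|\partial D\Phi_s|\le C\epsilon$ wherever $|D\Phi_s-I|<1$, with $C$ universal. Decrease $s_0$ so that $|D\Phi_s-I|\le\frac14$ at one interior point. For small $\epsilon$, continuity along paths of bounded length gives $|D\Phi_s-I|\le\frac12$ on $\mathcal O_{1/2}$.

We differentiate $\Phi_{s_0}(z)-z=\int_0^{s_0}X(\Phi_s(z))\,ds$ in $z$ and use the invariance of $\nabla X$ under $\Phi_s$:

$$\Big(\int_0^{s_0}D\Phi_s\,ds\Big)\nabla X=D\Phi_{s_0}-I+\int_0^{s_0}(\Gamma X)(\Phi_s)\,D\Phi_s\,ds.$$

The matrix in parentheses has a bounded inverse. Hence $\nabla X$ is bounded, and $X$ is Lipschitz up to the graph.

**Step 2: the energy density is integrable.** If $X_2\wedge X_3$ vanished on the graph, then $r\le C(h(\bar z)-z^0)$. This would give $\operatorname{vol}\{r<\rho\}\ge c\rho$, contradicting (2.9). After recentering and dilating, we may therefore assume that

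$$|X_a|+|F|\le C,\qquad|X_2\wedge X_3|\ge c\quad\text{on }\mathcal O.$$

Apply (3.4) to $v=W$. The number $r^2\cosh^2\alpha=\det(\gamma+j\otimes j)$ is the squared area of the projection of $X_2\wedge X_3$ onto $W^\perp$. This projection is uniformly injective on spacelike planes, so $r\cosh\alpha\ge c$. Together with (3.5) and $\operatorname{tr}\gamma\ge2r$, this gives $\operatorname{tr}\gamma\ge c$. Setting $\nu=|g(e_0,W)|\ge\cosh\alpha$, we also obtain

$$\Omega^{-1}=\frac{|W(r)|}{\nu}\le C|W(r^2)|\le C,\qquad\frac\omega\nu\le C.$$

The two estimates in (2.8) now imply

$$\int_{\mathcal O}T_{00}\,dV<\infty.\tag{6.1}$$

**Step 3: the flux tends to zero.** Since $dr$ is timelike, $|\partial\log r|\le C|W(\log r)|=C\nu\omega$. Integration along vertical segments gives $\int_{\mathcal O\cap S_\rho}\nu\omega\,dV\le C$.

Let $\psi_\rho$ equal $1$ for $r\ge\rho$, vanish for $r\le\rho/2$, and be linear in $\log r$ in between. Let $\chi\ge0$ be smooth in the chart and vanish near the base and the lateral boundary of $\mathcal O$. The functions $\chi\psi_\rho$ have compact support in $\mathcal O$ and are bounded in $W^{1,1}$.

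The components of the Einstein tensor of a Lipschitz metric are sums of bounded functions and first derivatives of bounded functions. Testing $G(\partial_0,\partial_0)=T(\partial_0,\partial_0)$ with $\chi\psi_\rho$ therefore shows that $T(W,W)\in L^1(\mathcal O_{3/4})$. By the dominant energy condition, all components of $T$ are integrable there. We then test $\operatorname{div}T=0$ with $\chi\psi_\rho\partial_0$, for a cutoff $\chi$ adapted to $\mathcal O_{3/4}$, and find

$$\int_{\mathcal O_{1/2}\cap S_\rho}T(e_0,W)\,\omega\,dV\le C.$$

Apply (2.6) with $v=e_0$ and $v'=W$. With all integrals taken over $\mathcal O_{1/2}\cap S_\rho$,

$$\int N^0\omega\,dV\le C\Big(\int T_{00}\frac\omega\nu\,dV\Big)^{1/2}\Big(\int\big(\nu+T(e_0,W)\big)\omega\,dV\Big)^{1/2}\longrightarrow0\tag{6.2}$$

as $\rho\to0$, by (6.1).

**Step 4: the chart covers a definite conformal length.** By (3.6), with integrals over $\mathcal O_{1/4}\cap S_\rho$,

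$$c\le\int\frac{|W(r)|}r\,dV\le C\Big(\int r^{-2}dV\Big)^{1/2}\Big(\int(\omega^2+|K|^2+1)\,dV\Big)^{1/2}.$$

The first factor is bounded by (2.9), since $r^{-2}\le C\operatorname{tr}\gamma^{-1}$ on $\mathcal O$. The contribution of $|K|^2+1$ tends to zero. Hence $\int_{\mathcal O_{1/4}\cap S_\rho}\omega^2dV\ge c$ for small $\rho$.

For small $r$, the level set of the area in $\mathcal O_{1/4}$ is a connected graph. Its projection to the circle of the variable $x$ is an arc $I_r$. Put $\ell(r)=\int_{I_r}\lambda\,dx\le C$. The last estimate gives $\int_{\rho/2}^\rho\ell(r)\,dr/r\ge c$. So there is $c_0\in(0,|t_0|)$ such that $\ell(r)\ge c_0$ on a subset of $(\rho/2,\rho)$ of measure at least $c_0$ for $dr/r$.

**Step 5: the flux is bounded below.** Take such an $r$, with $r<c_0/8$, and move the endpoints of $I_r$ toward each other along past-directed null curves of the quotient. Since $\partial_r\lambda\ge0$, the resulting arc at area $r'$ has conformal length at least $c_0-2r'$.

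Toward the future, this region widens at the speed of light. As $N$ is causal and $\operatorname{div}N\ge0$, the particle number over $I_r$ is at least that over the arc at area $r'$, for almost every $r$ and $r'$. We average over $r'\in(c_0/8,c_0/4)$. That part of the region contains a coordinate square of fixed size in a fixed compact slab. Since $N$ vanishes on no open set, compactness gives

$$\int_{I_r\times\mathbb T^2}N^0d\Sigma\ge n_0>0,$$

with $n_0$ independent of $r$.

The Killing fields are bounded, so every orbit meeting $\mathcal O_{1/4}$ has a fixed proportion of its area in $\mathcal O_{1/2}$. Since $N^0\omega\,dV=N^0d\Sigma\,dr/r$, the left-hand side of (6.2) is bounded below by a positive constant. This contradiction proves Theorem 1.3. ∎

## 7. Conclusions and perspectives

**In summary.** For generic data, the end of a maximal admissible Einstein–Euler areal flow is a genuine boundary for continuous metrics with square-integrable connection. The proof needs no description of the approach to the singularity.

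**Outlook.** Three questions remain open here.

- Does Theorem 1.3 hold for $H^1$ extensions? This would give Christodoulou's formulation for fluids within the Gowdy subclass.
- Does (4.1) follow from the entropy inequality for every finite-energy solution?
- Are generic flows even $C^0$-inextendible? By Appendix A, this would need a stronger condition than a nowhere vanishing twist.

## Appendix A. Optimality of the exponent

**A homogeneous solution.** Let $p=k^2\mu$ with $0<k<1$. Take $P=Q=H^a=0$, a fluid at rest, and coefficients depending on $r$ only. With $w=r\Omega^2\mu$, the Einstein–Euler system reduces to

$$\partial_r\log\lambda=(1-k^2)w,\qquad\partial_r\log(\Omega^2\lambda)=-\frac1{2r}+(1+k^2)w,$$

together with the constancy of $\mu\,(r\Omega\lambda)^{1+k^2}$. The last condition is equivalent to

$$\partial_r\log w=-\frac{1+3k^2}{4r}-(1-k^2)w,$$

which is solved on $r>1$ by $w=\frac34\big(r-r^{(1+3k^2)/4}\big)^{-1}$. As $r\downarrow1$,

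$$\lambda\asymp r-1,\qquad\Omega^2\lambda\asymp(r-1)^{\frac{1+k^2}{1-k^2}},\qquad \tau:=\int_1^r\Omega^2\lambda\,dr\asymp(r-1)^{\frac2{1-k^2}}.$$

**The extension.** In the coordinate $x'=x+\int dr/\lambda$, the metric reads

$$g=-2\,d\tau\,dx'+\Omega^2\lambda^2\,dx'^2+r\big((dy^2)^2+(dy^3)^2\big).$$

The coefficient $\Omega^2\lambda^2$ vanishes at $\tau=0$ and has bounded $\tau$-derivative $2\lambda\big(w-\frac1{4r}\big)$, while $dr/d\tau\asymp\tau^{-(1+k^2)/2}$. We extend these two coefficients by $0$ and $1$ for $\tau\le0$. The result is a continuous Lorentzian metric, of class $W^{1,q}_{\rm loc}$ for every $q<2/(1+k^2)$.

**A twisted torus action.** The solution is invariant under all translations of $\mathbb T^3$. Consider the subtorus generated by $X=\partial_x+X_2$ and $X_3$. Its orbits have area $\hat r=\big(r(r+\Omega^2\lambda^2)\big)^{1/2}$, and $d\hat r/dr\to1$ as $r\downarrow1$. The corresponding conformal length $r\lambda\,\hat r^{-1}d\hat r/dr$ tends to zero, so the contracting flow is maximal. Its twist is a non-zero multiple of the coefficient in

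$$X^\flat\wedge dX^\flat=\big(r\,\partial_r(\Omega^2\lambda^2)-\Omega^2\lambda^2\big)\,dr\wedge dx\wedge dy^2,$$

which is positive near $r=1$. All assumptions of Theorem 1.1 thus hold. Since $2/(1+k^2)\to2$ as $k\to0$, the optimality statement follows. ∎

## References

[1] B. K. Berger, P. T. Chruściel, J. Isenberg, V. Moncrief, Global foliations of vacuum spacetimes with $T^2$ isometry, *Ann. Phys.* 260 (1997).

[2] B. K. Berger, J. Isenberg, M. Weaver, Oscillatory approach to the singularity in vacuum spacetimes with $T^2$ isometry, *Phys. Rev. D* 64 (2001).

[3] P. Cameron, J. Sbierski, Spherically symmetric inextendibility of weak null singularities with Christoffel symbols in $L^s_{\rm loc}$, arXiv:2609.05167.

[4] A. Chambolle, S. Conti, G. Francfort, Korn–Poincaré inequalities for functions with a small jump set, *Indiana Univ. Math. J.* 65 (2016).

[5] D. Christodoulou, *The Formation of Black Holes in General Relativity*, EMS, 2009.

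[6] P. T. Chruściel, J. Isenberg, V. Moncrief, Strong cosmic censorship in polarised Gowdy spacetimes, *Class. Quantum Grav.* 7 (1990).

[7] P. G. Ciarlet, *Linear and Nonlinear Functional Analysis with Applications*, SIAM, 2013.

[8] M. Dafermos, A. D. Rendall, Inextendibility of expanding cosmological models with symmetry, *Class. Quantum Grav.* 22 (2005).

[9] M. Dafermos, A. D. Rendall, Strong cosmic censorship for $T^2$-symmetric cosmological spacetimes with collisionless matter, arXiv:gr-qc/0610075.

[10] G. Dal Maso, Generalised functions of bounded deformation, *J. Eur. Math. Soc.* 15 (2013).

[11] L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[12] N. Grubic, P. G. LeFloch, On the area of the symmetry orbits in weakly regular Einstein–Euler spacetimes with Gowdy symmetry, *SIAM J. Math. Anal.* 47 (2015).

[13] J. Isenberg, M. Weaver, On the area of the symmetry orbits in $T^2$ symmetric spacetimes, *Class. Quantum Grav.* 20 (2003).

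[14] B. Le Floch, P. G. LeFloch, Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection, arXiv:2605.31585.

[15] B. Le Floch, P. G. LeFloch, Finite-energy spacetimes with torus symmetry. Cauchy stability of Einstein–Euler and Einstein–Navier–Stokes areal flows, arXiv:2608.31171.

[16] P. G. LeFloch, A. D. Rendall, A global foliation of Einstein–Euler spacetimes with Gowdy-symmetry on $T^3$, *Arch. Ration. Mech. Anal.* 201 (2011).

[17] J. Luk, J. Sbierski, The formation of a weak null singularity in the interior of generic rotating black holes, arXiv:2604.04877.

[18] OpenAI, Generic future inextendibility with square-integrable connection near a fixed Kerr spacetime, preprint, github.com/openai/math, 2026.

[19] H. Ringström, Strong cosmic censorship in $T^3$-Gowdy spacetimes, *Ann. of Math.* 170 (2009).

[20] J. Sbierski, On the proof of the $C^0$-inextendibility of the Schwarzschild spacetime, *J. Phys. Conf. Ser.* 968 (2018).

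[21] J. Sbierski, On holonomy singularities in general relativity and the $C^{0,1}_{\rm loc}$-inextendibility of spacetimes, *Duke Math. J.* 171 (2022).

[22] J. Smulevici, Strong cosmic censorship for $T^2$-symmetric spacetimes with cosmological constant and matter, *Ann. Henri Poincaré* 9 (2008).

[23] J. Smulevici, On the area of the symmetry orbits of cosmological spacetimes with toroidal or hyperbolic symmetry, *Anal. PDE* 4 (2011).

[24] M. Weaver, On the area of the symmetry orbits in $T^2$ symmetric spacetimes with Vlasov matter, *Class. Quantum Grav.* 21 (2004).

[25] Strong cosmic censorship in $S^3$-Gowdy spacetimes: residual genericity and stable inextendibility, preprint, arXiv:2612.31023.
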